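\documentclass[10pt]{article}

\usepackage{amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}

\allowdisplaybreaks

\begin{document}

\title{Finite Time Blow-up for a Complex Fluid Model\\ of Oldroyd Type in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the two-dimensional incompressible Oldroyd system develops
singularities in finite time for every slip parameter $0<|a|<1$ (the
Johnson--Segalman fluid). The viscosity is positive, there is no external
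force, and the conformation tensor is positive definite. The initial data are
compactly supported, smooth away from one point, and belong to a H\"older
class in which the problem is locally well posed. The stress grows like
$(T-t)^{-10/9}$ while the velocity stays bounded. The singularity is built
from an infinite sequence of nested shear bands, each of which stretches the
next one as it relaxes.
\end{abstract}

\section{Introduction.}

This paper is about the formation of singularities in the following model of
an incompressible viscoelastic fluid:
\begin{equation}\label{Old}
\left\{
\begin{array}{l}
\partial_t v+v\cdot\nabla v-\nu\Delta v+\nabla p=\mu_1\dv\tau,
\qquad (t,x)\in\R^+\times\R^2,\\
\partial_t\tau+v\cdot\nabla\tau+\kappa\tau
 =W\tau-\tau W+a(D\tau+\tau D)+\mu_2D,\\
\dv v=0,\\
(v,\tau)|_{t=0}=(v_0,\tau_0).
\end{array}
\right.
\end{equation}
The unknowns are the velocity $v$, the pressure $p$ and the symmetric elastic
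stress $\tau$. The matrices $D$ and $W$ are the symmetric and antisymmetric
parts of $\nabla v=(\partial_jv_i)$, and $\nu,\mu_1,\mu_2>0$, $\kappa\ge0$.
The number $a\in[-1,1]$ is the slip parameter. The values $a=1,0,-1$ give the
upper convected, corotational and lower convected models, and the remaining
values give the Johnson--Segalman fluid \cite{JS}. Much of the mathematical
literature treats the whole family under the name Oldroyd-B.

For $a\neq0$, the physical states are those whose conformation tensor
\[
\sigma=I+\frac{2a}{\mu_2}\,\tau
\]
is positive definite. The flow preserves this condition and decreases the free
energy
\begin{equation}\label{free}
\frac12\int|v|^2dx+\frac{\mu_1\mu_2}{4a^2}\int(\tr\sigma-\log\det\sigma-2)\,dx .
\end{equation}

Our starting point is the work of F.~Lin and T.~Zhang \cite{LinTZhang}, which
follows \cite{LinPZhang}. They consider a viscous fluid with stress
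$\tau=-\nabla\phi\otimes\nabla\phi$, where $\phi$ is transported. This stress
obeys the constitutive law in (\ref{Old}) with $a=-1$ and $\kappa=\mu_2=0$.
They show that, although the stress does not diffuse, small perturbations of a
nontrivial equilibrium in $\R^3$ are global. The question behind this and many
related results is whether the viscosity of the fluid can keep a
non-diffusive elastic stress regular when the data are large. It is of
particular interest in the plane, where the Navier--Stokes equations
themselves cause no trouble; see the surveys \cite{LinSurvey,RT}.

For (\ref{Old}), local solutions and small global solutions were obtained in
\cite{GS1,CM,ZFZ}. Local well-posedness for
$(v_0,\tau_0)\in C^{1,\gamma}\times C^\gamma$ with decay at infinity is
treated in \cite{Con,CL}. Small data results for neighbouring models can be
found in \cite{LLZ} and, more recently, in \cite{JXY,Zhu}. For large data,
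there are global weak solutions when $a=0$ \cite{LM}, and one-dimensional
shear flows are global \cite{GS2}. Global regularity is also known for some
planar models with stress diffusion \cite{CK,ER}. Without diffusion, a planar
solution can break down only if $\int\|\tau\|_{L^\infty}dt$ diverges
\cite{CM,LMZ}. In the negative direction, \cite{EM} proves ill-posedness in
$L^\infty$ for a model of Oldroyd type. To our knowledge, no solution of
(\ref{Old}) with finite energy and positive definite conformation tensor was
known to blow up. Our result is the following.

\begin{thm}\label{main}
Let $0<|a|<1$. There is $\gamma\in(0,1)$, depending only on $a$, with the
following property. For all $\nu,\mu_1,\mu_2>0$ and $\kappa\geq0$ there are
compactly supported data, smooth away from the origin,
\[
v_0\in C^{1,\gamma}(\R^2),\qquad \tau_0\in C^{\gamma}(\R^2),\qquad
\dv v_0=0,\qquad I+\frac{2a}{\mu_2}\tau_0\geq\frac12I,
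\]
a time $T<\infty$, and a solution
\[
(v,\tau)\in C([0,T);C^{1,\gamma}\times C^\gamma)\cap L^\infty_{loc}([0,T);L^2)
\]
of {\rm(\ref{Old})} such that $\sup_{t<T}\|v(t)\|_{L^2\cap L^\infty}<\infty$ and
\begin{equation}\label{rate}
\frac{C^{-1}}{(T-t)^{10/9}}\leq|\tau(t,0)|
\leq\|\tau(t)\|_{L^\infty}+\|\nabla v(t)\|_{L^\infty}
\leq\frac{C}{(T-t)^{10/9}},\qquad 0\le t<T.
\end{equation}
\end{thm}

Extending this solution independently of $x_3$ gives blow-up for the
three-dimensional system on $\R^2\times\mathbb{T}$. The theorem has two
limitations. The exponent $\gamma$ is small, and we do not obtain data that are
$C^\infty$ at the origin. Also, the values $a=0,\pm1$ are not covered, so we
make no claim about the upper convected model or the model of
\cite{LinTZhang}; see Remark \ref{endpoints}.

It suffices to treat $0<a<1$, because replacing $\sigma$ by
$(\tr\sigma)I-\sigma$ turns $a$ into $-a$ and only changes the pressure. After
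a rescaling of $t$ and $x$, which changes $\kappa$, the system becomes
\begin{equation}\label{sys}
\left\{
\begin{array}{l}
\partial_t v+v\cdot\nabla v-\Delta v+\nabla p=\dv\sigma,\qquad \dv v=0,\\
\partial_t\sigma+v\cdot\nabla\sigma=\cL(\nabla v)\sigma-\kappa(\sigma-I),
\end{array}
\right.
\end{equation}
where
\[
\cL(A)\sigma=(\alpha A-\beta A^\top)\sigma+\sigma(\alpha A^\top-\beta A),
\qquad \alpha=\frac{1+a}2,\quad\beta=\frac{1-a}2 .
\]
We work with (\ref{sys}) from now on, and set
$q=2\sqrt{\alpha\beta}=\sqrt{1-a^2}$.

The proof rests on three observations.
\begin{description}
\item[(1)] A thin layer carrying a large tension $m$ along itself is unstable.
If it is released, it shears by a total amount $\pi/q$ and comes to rest. A
second, much thinner layer inside it, tilted by a small angle $\theta$, can be
tuned to stay in the unstable state during this event. It is then stretched,
and its tension becomes approximately
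\[
m\Big(1+\frac{2\pi a}{\sqrt{1-a^2}}\,\theta\Big).
\]
Later it is released in turn and stretches a third layer, and so on.
\item[(2)] The layer with tension $m$ is released at about the time
$T-m^{-9/10}$. By then the instability has amplified it by
$\exp(cm^{1/10})$, so it is exponentially small in the initial data.
\item[(3)] Stability estimates along particle paths cost a factor
$\exp(Cm^{1/10})$, regardless of how thin the layers are. Hence a thickness
$\exp(-C'm^{1/10})$ is enough. Together with (2), this makes the data H\"older
continuous.
\end{description}

The instability in (1) is classical. It is the viscous form of the short wave
instability discussed in \cite{JRS}, and the phase plane of a single layer is
the one used for shear banding in \cite{MNP}. The search for singularities in
H\"older classes with small exponent follows Elgindi \cite{Elg}. The use of
infinitely many structures on separated scales, each amplifying the next, is
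borrowed from C\'ordoba, Mart\'{\i}nez-Zoroa and Zheng \cite{CMZ,CMZZ}, and
it also recalls the staircase laminates of \cite{CFM}. The variables used in
(3) are a form of Alinhac's good unknown \cite{Ali}.

Section \ref{S2} contains the \textit{a priori} estimates, which reduce the
problem to ordinary differential equations. Theorem \ref{main} is proved in
Section \ref{S3}. Two technical lemmas are left to the Appendix.

\textbf{Notation.} We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$ and
$[\cdot]_r$ for the homogeneous H\"older seminorm of non-integer order $r$.
The matrix $J$ is the rotation by $\pi/2$, $x^\perp=Jx$, and $\mathbb P$ is the
Leray projector. A solution is \emph{smooth} if $v$ and $\sigma-I$ belong to
$C^1([0,T];H^n)$ for all $n$. It is \emph{symmetric} if $v$ is odd and
$\sigma$ is even in $x$. By the usual energy estimates, smooth solutions exist
locally, are unique, and can be continued as long as $\nabla v$ and $\sigma$
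are bounded.

\section{\textit{A priori} estimates}\label{S2}

Throughout this section $T\leq1$, the function $M\geq1+\kappa$ is Lipschitz and
nondecreasing on $[0,T]$, and $\Lambda$ is a number with
\begin{equation}\label{Lambda}
\Lambda\geq1+\log M(T)+\int_0^TM\,dt .
\end{equation}
Constants are absolute, apart from their dependence on H\"older exponents. We
write $f\lesssim g$ for $f\leq e^{C\Lambda}g$. We need the forced system
\begin{equation}\label{forced}
\left\{
\begin{array}{l}
\partial_t v+v\cdot\nabla v-\Delta v+\nabla p=\dv(\sigma+G_1),\qquad\dv v=0,\\
\partial_t\sigma+v\cdot\nabla\sigma=\cL(\nabla v)\sigma-\kappa(\sigma-I)+G_2,
\end{array}
\right.
\end{equation}
with $G=(G_1,G_2)\in C([0,T];H^n)$ for all $n$.

\begin{lem}\label{tame}
Let $(v,\sigma)$ be a smooth solution of {\rm(\ref{forced})} on $[0,T]$ with
\begin{equation}\label{boot}
\|v(t)\|_\infty\leq2,\qquad
\|\nabla v(t)\|_\infty+\|\sigma(t)\|_\infty\leq2M(t).
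\end{equation}
Then for $r\in(0,2)\setminus\{1\}$,
\[
\sup_t\big(\|v\|_{C^{1+r}}+\|\sigma\|_{C^r}\big)\lesssim
1+\|v(0)\|_{C^{1+r}}+\|\sigma(0)\|_{C^r}+\sup_t\|G\|_{C^r}.
\]
\end{lem}

\begin{proof}
Applying dyadic blocks to Duhamel's formula (see \cite{BCD}) gives
\[
[\nabla v(t)]_r\leq C[\nabla v(0)]_r+C\sup_{[0,t]}\,[\sigma+G_1-v\otimes v]_r .
\]
Since $\|v\|_\infty\le2$, we have
$[v\otimes v]_r\leq C[v]_r\leq C[\nabla v]_r^{r/(1+r)}$, so this term can be
absorbed. For the transport equation, the product and interpolation
inequalities in H\"older spaces give
\[
[\sigma(t)]_r\leq C[\sigma(0)]_r+C\int_0^t\big(\|\nabla v\|_\infty[\sigma]_r
+\|\sigma\|_\infty[\nabla v]_r+[G_2]_r\big)dt'.
\]
We conclude by Gronwall's inequality for $\sup_{[0,t]}[\sigma]_r$.
\end{proof}

The next lemma turns approximate solutions into exact ones. Its hypothesis
involves only the product of an $L^4$ norm and a $C^{1/2}$ norm, which scale
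in opposite ways in the plane.

\begin{lem}\label{stab}
There is a constant $C_0$ with the following property. Let
$(\bar v,\bar\sigma)$ be a smooth solution of {\rm(\ref{forced})} on $[0,T]$
with $\|\bar v\|_\infty\leq1$ and
$\|\nabla\bar v\|_\infty+\|\bar\sigma\|_\infty\leq M$. Put
\[
\varepsilon=\sup_t\|G\|_4,\qquad
N=1+\|\bar v(0)\|_{C^{3/2}}+\|\bar\sigma(0)\|_{C^{1/2}}+\sup_t\|G\|_{C^{1/2}},
\]
and assume $e^{C_0\Lambda}(\varepsilon N)^{1/2}\leq1/4$. Then the solution
$(v,\sigma)$ of {\rm(\ref{sys})} with the same initial data is smooth on
$[0,T]$. If $X$ and $\bar X$ are the flows of $v$ and $\bar v$, then
\begin{equation}\label{close}
\big|(v,\nabla v,\sigma)\circ X-(\bar v,\nabla\bar v,\bar\sigma)\circ\bar X\big|
\leq e^{C_0\Lambda}(\varepsilon N)^{1/2}\quad\hbox{on }[0,T]\times\R^2.
\end{equation}
\end{lem}

\begin{proof}
For $0\leq\lambda\leq1$, let $(v,\sigma)$, with flow $X$, solve (\ref{forced})
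with the given initial data and the force
\[
(1-\lambda)\tilde G,\qquad \tilde G=G\circ\bar X\circ X^{-1}.
\]
For $\lambda=0$ this is $(\bar v,\bar\sigma)$. The usual $H^n$ estimates apply
to the unknowns $(v,\sigma-I,X^{-1}-\mathrm{id})$. They show that existence on
$[0,T]$ is an open condition on $\lambda$, that the solution is differentiable
in $\lambda$, and that all its norms are bounded as long as (\ref{boot})
holds. Since (\ref{close}) is strictly stronger than (\ref{boot}), it suffices
to prove (\ref{close}) on any interval of parameters $[0,\lambda_0]$ on which
(\ref{boot}) holds. We shall use
\begin{equation}\label{interp}
\|f\|_\infty\leq C\|f\|_4^{1/2}[f]_{1/2}^{1/2}.
\end{equation}
In particular $\|G\|_\infty\leq1$.

\emph{Step 1. The differentiated equations.} Set
\[
\zeta=(\partial_\lambda X)\circ X^{-1},\qquad
D_\lambda=\partial_\lambda+\zeta\cdot\nabla,\qquad D_t=\partial_t+v\cdot\nabla .
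\]
Then $\dv\zeta=0$, the operators $D_\lambda$ and $D_t$ commute, and
$w:=D_\lambda v=D_t\zeta$. Moreover
\[
D_\lambda\nabla v=\nabla w-\nabla v\nabla\zeta,\qquad
D_\lambda\dv U=\dv(D_\lambda U-U\nabla\zeta^\top)
\]
for every matrix field $U$. Therefore
\begin{align*}
\partial_tw-\Delta w+\nabla D_\lambda p=\dv\big(&D_\lambda\sigma-\tilde G_1
-w\otimes v-\nabla v\nabla\zeta\\
&-(\nabla v+\sigma+(1-\lambda)\tilde G_1)\nabla\zeta^\top+p\nabla\zeta^\top\big).
\end{align*}
Let $z=\mathbb Pw$ and $Y=\|D_\lambda\sigma\|_4+M\|\zeta\|_{W^{1,4}}$. Both
vanish at $t=0$. Since
$\dv w=\dv(\zeta\cdot\nabla v)=\partial_i\zeta_j\partial_jv_i$, we have
\begin{equation}\label{Qw}
\|w-z\|_{W^{1,4}}\leq CY .
\end{equation}
The pressure is a singular integral of a field bounded by $CM$, so
$\|p\|_{BMO}\leq CM$. By \cite{CLMS}, the product of a divergence free field
in $L^4$ and a gradient in $L^{4/3}$ lies in the Hardy space. Hence, for every
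test field $\omega$,
\[
\Big|\int p\,\partial_i\zeta\cdot\nabla\omega_i\,dx\Big|
\leq CM\|\nabla\zeta\|_4\|\nabla\omega\|_{4/3}.
\]
It follows that
\begin{equation}\label{zeq}
\partial_tz-\Delta z=\mathbb P\dv f,\qquad
\|f\|_4\leq C(Y+\|z\|_4+\varepsilon).
\end{equation}
We also apply $D_\lambda$ to the stress equation and use
$D_t\nabla\zeta=\nabla w-\nabla\zeta\nabla v$. With (\ref{Qw}) this gives
\begin{equation}\label{Yeq}
\dot Y\leq(CM+\dot M/M)Y+CM\|z\|_{W^{1,4}}+\varepsilon .
\end{equation}

\emph{Step 2. The $L^4$ estimate.} Let $Z(t)=\int_0^t\|f\|_4^4\,dt'$. By
maximal regularity for the heat equation, and since
$t^{-1/2}\in L^{4/3}(0,1)$,
\[
\|z(t)\|_4^4+\int_0^t\|z\|_{W^{1,4}}^4dt'\leq CZ(t).
\]
Put $\tilde M=M+\dot M/M$. As $M$ is nondecreasing, (\ref{Yeq}) and
(\ref{zeq}) yield
\begin{align*}
Y^4(t)&\leq C\int_0^t\tilde M(Y^4+\varepsilon^4)\,dt'+CM(t)Z(t),\\
M(t)Z(t)&\leq C\int_0^t\tilde M(Y^4+MZ+\varepsilon^4)\,dt'.
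\end{align*}
Since $\int_0^T\tilde M\le\Lambda$, Gronwall's inequality gives
\begin{equation}\label{L4}
\sup_t\,(Y+\|w\|_4+\|f\|_4)\lesssim\varepsilon .
\end{equation}

\emph{Step 3. The $L^\infty$ estimate.} The flows preserve area and have
Lipschitz constants $\lesssim1$. By Lemma \ref{tame}, the field
$(v,\nabla v,\sigma)$ and its composition with $X$ have $C^{1/2}$ norms
$\lesssim N$. Integrating (\ref{L4}) in $\lambda$ and using (\ref{interp}), we
obtain (\ref{close}) for $v$ and $\sigma$.

For $\nabla v$, let $P=e^{\rho^2\Delta}$, with kernel $k_\rho$. Then
\[
D_\lambda(\partial_jPv)=\partial_jPw
+\int\partial_jk_\rho(x-y)\,(\zeta(x)-\zeta(y))\cdot\nabla v(y)\,dy .
\]
By Morrey's inequality the integral is at most $C\rho^{-1/2}Y$. The same bound
holds for $\nabla P(w-z)$ by (\ref{Qw}). Duhamel's formula gives
\[
\|\nabla Pz(t)\|_\infty\leq C\int_0^t(\rho^2+t-t')^{-5/4}\|f\|_4\,dt'
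\lesssim\rho^{-1/2}\varepsilon .
\]
Thus $|\partial_\lambda((P\nabla v)\circ X)|\lesssim\rho^{-1/2}\varepsilon$,
while $|\nabla v-P\nabla v|\lesssim\rho^{1/2}N$. The choice
$\rho=\varepsilon/N$ finishes the proof.
\end{proof}

We now describe the ordinary differential equations. A \emph{history} is a
pair $\cH=(A,\sigma)$ of continuous matrix functions on $[0,T]$, with
$\tr A=0$ and $\sigma$ symmetric, such that
\[
\dot\sigma=\cL(A)\sigma-\kappa(\sigma-I).
\]
For example, a symmetric solution of (\ref{sys}) has the history
$(\nabla v(t,0),\sigma(t,0))$. Let $\dot F=AF$, $F(0)=I$. The \emph{frame} of a
unit vector $b$ is $\bt=Fb/|Fb|$, $\bn=\bt^\perp$. From now on the indices
$1,2$ refer to such a frame. Two histories are \emph{$\epsilon$-close} if $A$
and $\sigma$, and their components in the frame of each $b$, differ by at most
$\epsilon$ on $[0,T]$.

A \emph{layer} in $\cH$ with direction $b$ is a history of the form
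\begin{equation}\label{layer}
A'=A-s_{12}\,\bt\otimes\bn,\qquad\sigma'=\sigma+s .
\end{equation}
In other words, the symmetric matrix $s$ solves
\begin{equation}\label{layerODE}
\dot s=\cL(A)s-\kappa s-s_{12}\,\cL(\bt\otimes\bn)(\sigma+s).
\end{equation}
Formula (\ref{layer}) says that the Stokes flow of a thin layer of stress is a
shear. The following lemma, proved in the Appendix, makes this precise. For
compactly supported symmetric $s$, the decaying solution of
$-\Delta u+\nabla p=\dv s$, $\dv u=0$ is $u=\nabla^\perp\Psi$, where
$\Psi=\mathcal K*s$. The entries of $\mathcal K$ are obtained by applying the
trace free part of the Hessian to a multiple of $|x|^2\log|x|$. They are
homogeneous of degree zero and smooth away from the origin.

\begin{lem}\label{thin}
Let $0<h\leq1/3$, $L>0$, $|b|=1$, $\det F=1$ and $|F|\lesssim1$. Let $\Sigma$
be a smooth symmetric matrix field, supported in the unit disc, with
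$\|\Sigma\|_{C^{10}}\lesssim1$. Let $u$ be the Stokes flow of
\[
s(x)=\Sigma\Big(\frac{b\cdot F^{-1}x}{L},\frac{b^\perp\cdot F^{-1}x}{hL}\Big),
\]
and let $\cE=\nabla u+s_{12}\,\bt\otimes\bn$. Then
\begin{gather}
\|\cE\|_\infty+L^{-1/2}\|\cE\|_4+\|u\cdot\nabla s\|_\infty
\lesssim h\log(1/h),\label{thin1}\\
|u(x)|\lesssim\frac{L^2}{L+|x|},\qquad
\|\nabla^{1+j}u\|_\infty\lesssim(hL)^{-j}\quad(j=0,1,2).\label{thin2}
\end{gather}
\end{lem}

The main result of this section says that a layer can be inserted into a
solution.

\begin{lem}\label{insert}
There is a constant $C_\sharp$ with the following property. Let $(v,\sigma)$ be
a smooth symmetric solution of {\rm(\ref{sys})} on $[0,T]$, and let
$0<\ell\leq1$. Assume that
\begin{gather*}
\|v\|_\infty\leq\tfrac12,\qquad\|\nabla v\|_\infty+\|\sigma\|_\infty\leq M,\\
\|v(0)\|_{C^{1+r}}+\|\sigma(0)\|_{C^r}\leq e^\Lambda\ell^{-r}
\qquad(r=\tfrac12,\tfrac32).
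\end{gather*}
Let $|b|=1$ and $|s_0|\leq1$. Assume that for $0\leq\eta\leq1$ the solution
$s(t,\eta)$ of {\rm(\ref{layerODE})} in the history of $(v,\sigma)$, with
$s(0,\eta)=\eta s_0$, satisfies $|s(t,\eta)|\leq M(t)$ on $[0,T]$. Put
$\ell'=e^{-3C_\sharp\Lambda}\ell$. Then there is a smooth symmetric solution
$(v^+,\sigma^+)$ of {\rm(\ref{sys})} on $[0,T]$ such that:
\begin{description}
\item[(i)] its history is $e^{-\Lambda}$-close to the layer given by $s(t,1)$;
\item[(ii)] for each $t$, $\|v^+\|_\infty\leq\|v\|_\infty+e^{-\Lambda}$ and
\[
\|\nabla v^+\|_\infty+\|\sigma^+\|_\infty\leq\|\nabla v\|_\infty+\|\sigma\|_\infty
+2\max_\eta|s(t,\eta)|+e^{-\Lambda};
\]
\item[(iii)] at $t=0$ we have $|\sigma^+-\sigma|\leq|s_0|$. The difference of
the initial data is supported in the unit disc, and its norm in
$C^{1+r}\times C^r$ is at most $C|s_0|(\ell')^{-r}$ for $0<r<2$. Where
$|x|\geq\ell$, its derivatives of order $j$ are at most $C_j|s_0||x|^{-j}$.
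\end{description}
\end{lem}

\begin{proof}
Let $h=e^{-C_\sharp\Lambda}$ and $L=h^2\ell$, so that $\ell'=hL$. The constants
hidden in $\lesssim$ will not depend on $C_\sharp$. Write $(A,\sigma^0)$ for
the history of $(v,\sigma)$. Fix a smooth even function $0\leq\chi\leq1$,
supported in the unit disc and equal to $1$ for $|x|\le1/2$. Define
\[
s(t,x)=s\Big(t,\chi\Big(\frac{b\cdot F^{-1}x}{L},
\frac{b^\perp\cdot F^{-1}x}{hL}\Big)\Big).
\]
The solution $s(t,\eta)$ vanishes for $\eta=0$, and by Gronwall's inequality
its first ten derivatives in $\eta$ are $\lesssim1$. So Lemma \ref{thin}
applies at each time. Let $u=\nabla^\perp\Psi$ be the Stokes flow of $s$, and
set
\[
\tilde u=\nabla^\perp(\chi\Psi),\qquad\tilde\cE=\cE-\nabla(u-\tilde u),\qquad
\bar v=v+\tilde u,\qquad\bar\sigma=\sigma+s .
\]
Since $F^{-1}x$ is transported by $Ax$, equation (\ref{layerODE}) shows that
$(\bar v,\bar\sigma)$ solves (\ref{forced}) with
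\begin{align*}
G_1={}&\chi\,\partial_t\Psi\,J+\bar v\otimes\bar v-v\otimes v+\nabla(u-\tilde u),\\
G_2={}&(v-Ax+\tilde u)\cdot\nabla s-\cL(\nabla v-A)s
+s_{12}\cL(\bt\otimes\bn)(\sigma-\sigma^0)\\
&+\tilde u\cdot\nabla\sigma-\cL(\tilde\cE)\bar\sigma .
\end{align*}

By Lemma \ref{tame} and interpolation,
\[
\|\nabla^2v\|_\infty+\|\nabla\sigma\|_\infty\lesssim\ell^{-1},\qquad
[\nabla\sigma]_{1/2}\lesssim\ell^{-3/2}.
\]
The support of $s$ has area at most $\pi hL^2$. On it we have $|x|\lesssim L$,
$\tilde u=u$, $|\nabla^js|\lesssim(hL)^{-j}$ for $j\le2$, and
$|\partial_ts|\lesssim h^{-1}$. The homogeneity of $\mathcal K$ and
(\ref{thin2}) now give, for $j\le2$,
\[
|\partial_t\Psi|\lesssim L^2,\quad|\nabla\partial_t\Psi|\lesssim\frac Lh,\quad
|\nabla^j(u-\tilde u)|\lesssim\frac{L^2}{(1+|x|)^{1+j}},\quad
\|\tilde u\|_4\lesssim L^{3/2}.
\]
In particular $\|G_1\|_4\lesssim L^{3/2}$.

The first three terms of $G_2$ vanish outside the support of $s$. On that set
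$|v-Ax|\lesssim L^2/\ell=h^2L$ and
$|\nabla v-A|+|\sigma-\sigma^0|\lesssim h^2$. With (\ref{thin1}), these three
terms are therefore $\lesssim h\log(1/h)$ pointwise. The fourth term has $L^4$
norm $\lesssim L^{3/2}/\ell$, and the last one is controlled by (\ref{thin1}).
The same bounds and the product rule show that every term of $G$ has $C^{1/2}$
norm $\lesssim(hL)^{-1/2}$. In the notation of Lemma \ref{stab}, we have proved
\[
\varepsilon\lesssim L^{1/2}h\log(1/h),\qquad N\lesssim(hL)^{-1/2},\qquad
\varepsilon N\lesssim h^{1/3}.
\]

Take $C_\sharp$ large and apply Lemma \ref{stab}, with $4M$ and $5\Lambda$ in
place of $M$ and $\Lambda$. The resulting solution $(v^+,\sigma^+)$ is
symmetric by uniqueness, so both flows fix the origin. Since
$\nabla\bar v=\nabla v-s_{12}\,\bt\otimes\bn+\tilde\cE$, assertions (i) and
(ii) follow from (\ref{close}) and (\ref{thin1}). Comparing the frames in (i)
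costs only another factor $\lesssim1$. At $t=0$ we have $F=I$ and
$\Sigma=\chi s_0$, so (\ref{thin2}) holds with the constant $C|s_0|$. Together
with the homogeneity of $\mathcal K$, this gives (iii).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S3}

We first write a history in the frame of a vector $b$. Define
\[
E=A_{11},\quad d=A_{12}+A_{21},\quad S=d+\sigma_{12},\quad
H=\beta\sigma_{11}+\alpha\sigma_{22},\quad g=\beta\sigma_{11}-\alpha\sigma_{22}.
\]
Thus $E$ is the stretching rate, $d$ the shear rate and $S$ the total shear
stress. The quantity $\cD=(4E^2+d^2)^{1/2}$ does not depend on the frame.
Relative to the rotating frame, the velocity gradient is
$\left(\begin{smallmatrix}E&d\\0&-E\end{smallmatrix}\right)$. Hence
\begin{equation}\label{frame}
\begin{aligned}
\dot H&=2aEg-\kappa H+\kappa,\\
\dot g&=2aEH+q^2d\sigma_{12}-\kappa g-a\kappa,\\
\dot\sigma_{12}&=-gd-\kappa\sigma_{12}=(g-\kappa)\sigma_{12}-gS .
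\end{aligned}
\end{equation}
All our histories will have $\sigma>0$. Then $|g|\leq H$, the numbers $H$ and
$|\sigma|$ are comparable, and
\begin{equation}\label{det}
g^2+q^2\sigma_{12}^2=H^2-q^2\det\sigma,\qquad
\frac d{dt}\det\sigma\leq\kappa\tr\sigma .
\end{equation}
A layer with direction $b$ has the same frame, and the same $E$ and $S$, as the
history that contains it. It satisfies
\begin{equation}\label{s12}
d'=d-s_{12},\qquad\dot s_{12}=(g'-\kappa)s_{12}+(g-g')d .
\end{equation}

Let $\varphi$ be the angle from the frame of $b$ to the frame of another
vector. Then
\begin{equation}\label{angle}
\dot\varphi=-E\sin2\varphi-d\sin^2\varphi .
\end{equation}
In the second frame, $E$, $d$ and $\sigma_{12}$ are replaced by
\begin{equation}\label{rot}
\begin{gathered}
E\cos2\varphi+\tfrac12d\sin2\varphi,\qquad d\cos2\varphi-2E\sin2\varphi,\\
\sigma_{12}\cos2\varphi+\tfrac12(\sigma_{22}-\sigma_{11})\sin2\varphi,
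\end{gathered}
\end{equation}
while $H$ and $g$ change by $O(|\varphi\sigma_{12}|+\varphi^2|\sigma|)$.

\medskip
\noindent\textbf{The parameters.} In this section $C$, $c$ and the constants in
$O(\cdot)$ depend only on $a$. We choose, in this order, large constants $C_1$
and $C_2$ and a small angle $\theta$, all depending only on $a$. Constants $C'$
may depend on $C_1$, and constants $C''$ on $C_1$ and $C_2$, but neither
depends on $\theta$. Last we choose $m_0$ large, depending on $a$, $\theta$ and
$\kappa$. Put
\[
\delta=\theta^{1/2},\qquad\varphi_k=(-1)^k\theta,\qquad c_0=\frac{2\pi a}q,\qquad
m(t)=(T-t)^{-10/9},
\]
where $T$ is fixed by $m(0)=(1-\theta)m_0$. Note that $9m^{1/10}$ is a
primitive of $m$. We shall construct numbers $m_0<m_1<\cdots$, starting with
$m_1=(1+c_0\theta)m_0$. They determine the times
\[
m(t_k)=m_{k-1},\qquad t_k^\pm=t_k\pm m_{k-1}^{-19/20}\quad(k\geq1),\qquad t_0^-=0 .
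\]
The first history $\cH_0$ is $A=0$,
$\sigma=\mathrm{diag}(1+m_1e^{-\kappa t},1)$.

\medskip
\noindent\textbf{The induction hypothesis $(\mathrm P_k)$, $k\geq1$.} There are
a history $\cH_k=(A_k,\sigma_k)$, a unit vector $b_k$ and constants $m_k,S_k$
with the following properties. Components are taken in the frame of $b_k$.
\begin{description}
\item[(a)] $|m_k/m_{k-1}-1-c_0\theta|\leq\frac12c_0\theta$ and
$|S_k+\frac\beta{2\alpha}\varphi_km_k|\leq C_1\theta m_k$.
\item[(b)] $|A_k-A_{k-1}|+|\sigma_k-\sigma_{k-1}|\leq\exp(-m_k^{1/30})$ on
$[0,t_{k-1}^-]$. If $k\geq2$, then in $\cH_{k-1}$ at time $t_{k-1}^-$ the angle
from the frame of $b_{k-1}$ to that of $b_k$ equals $\varphi_{k-1}$.
\item[(c)] On $[t_{k-1}^-,t_k]$,
\[
g>0,\qquad|\sigma_{12}|\leq2\delta m,\qquad|E|+|S|+|H-\beta m|\leq C_2\theta m .
\]
Moreover $\int_{t_{k-1}^-}^{t_k^-}\cD\,dt\leq C_2\theta$.
\item[(d)] $|\sigma_{12}(t_k)+(-1)^k\delta m(t_k)|\leq1$, and on $[t_k^-,T]$,
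\[
|E|+|S-S_k|+|H-\beta m_k|\leq m_k^{4/5}.
\]
\item[(e)] $\|\cD\|_{L^\infty(t_k^+,T)}\leq m_k^{2/3}$ and
$\|\cD\|_{L^2(t_k^+,T)}\leq m_k^{1/10}$.
\end{description}
Condition (c) says that the $k$-th layer is held in its unstable state. By (d)
it is released at time $t_k$, and by (e) it is almost at rest afterwards.

By (a), the intervals $[t_k^-,t_k^+]$ are disjoint, and
$T-t_k^-\leq Cm_k^{-9/10}$. If $(\mathrm P_1),\dots,(\mathrm P_k)$ hold, then
(b) shows that $\sigma_k(0)$ is within $1/4$ of $\mathrm{diag}(1+m_1,1)$.
Hence $\sigma_k>0$, and (b)--(d) and (\ref{det}) give
\begin{equation}\label{detsmall}
|\sigma_k|+\det\sigma_k\leq C\min(m,m_k)\quad\hbox{on }[0,T].
\end{equation}

The release is described by the next lemma, which is proved in the Appendix.

\begin{lem}\label{release}
Suppose that a history satisfies {\rm(a)} and {\rm(d)}, that $g(t_k)>0$, and
that $\sigma>0$ and $\det\sigma\leq Cm_k$ on $[t_k^-,T]$. Then
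$\int_{t_k^-}^T|d|\,dt\leq C$. For $t\geq\frac12(t_k+t_k^+)$,
\begin{gather*}
\int_{t_k^-}^td\,dt'=(-1)^k\frac\pi q+O(\delta),\\
\sigma_{12}=S_k+O(m_k^{4/5}),\qquad|g+\beta m_k|\leq C'\theta^2m_k .
\end{gather*}
\end{lem}

The following induction step is the heart of the construction.

\begin{lem}\label{step}
Let $k\geq0$ and assume $(\mathrm P_j)$ for $1\leq j\leq k$. Then there are a
direction $b_{k+1}$, a symmetric matrix $s_0$, and a time $t_*$ with
$m(t_*)\geq cm_k$, such that the layers in $\cH_k$ with $s(0,\eta)=\eta s_0$,
$0\leq\eta\leq1$, satisfy
\begin{equation}\label{profile}
|s(t,\eta)|\leq\exp(-c\theta m_k^{1/10})\ \hbox{ on }[0,t_*],\qquad
|s(t,\eta)|\leq C''m_k\ \hbox{ on }[t_*,T].
\end{equation}
Moreover, every history that is $\exp(-m_k^{1/10})$-close to the layer with
$\eta=1$ satisfies $(\mathrm P_{k+1})$.
\end{lem}

\begin{proof}
We treat $k\geq1$ first. Choose $b=b_{k+1}$ as (b) prescribes. Let $B\ge2$ be a
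constant depending only on $a$, to be fixed in Step 4, and define $t_*$ by
\[
m(t_*)=\max\{m(0),B^{-10}m(t_k)\}.
\]
Components of $\cH_k$ in the frame of $b_k$ carry a hat. Those in the frame of
$b$ carry no mark, and those of the new layer carry a prime.

\emph{Step 1. The history $\cH_k$ in the new frame after time $t_k^-$.} By (d),
Lemma \ref{release} and (\ref{angle}), the angle $\varphi$ between the two
frames has total variation $O(\theta^2)$ on $[t_k^-,T]$. So
$\varphi=\varphi_k+O(\theta^2)$. By (\ref{rot}), on this interval
\begin{equation}\label{ES}
E=\varphi_k\hat d+O(\theta^2|\hat d|+m_k^{4/5}),\qquad S=S^\flat+O(m_k^{4/5}),
\end{equation}
where
\[
S^\flat=S_k\cos2\varphi+\tfrac12(\hat\sigma_{22}-\hat\sigma_{11})\sin2\varphi .
\]
By (\ref{frame}), the total variation of $\hat\sigma$ there is $O(m_k)$.
Therefore
\begin{equation}\label{BV}
|E|+|S|+\int_{t_k^-}^T|\dot S^\flat|\,dt\leq C'\theta m_k,\qquad
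\int_{t_k^-}^T|E|\,dt\leq C\theta .
\end{equation}

\emph{Step 2. The history $\cH_k$ in the new frame before time $t_k$.} Let
$j\leq k$. By (b), the histories $\cH_k$ and $\cH_j$ differ by at most
$\exp(-m_j^{1/40})$ on $[0,t_j^-]$. By (a) and (c), the integral of $\cD$ over
this interval is at most $C''\log m_j$. So the propagators of $\dot F=AF$ are
bounded by a power of $m_j$. It follows that frames and frame components of
$\cH_k$ and $\cH_j$ differ by less than $1/m_j$ on $[0,t_j^-]$.

Let $\omega_j$ be the angle in $\cH_k$, at time $t_j^-$, from the frame of
$b_j$ to that of $b$. Then $\omega_k=\varphi_k$. Applying (\ref{angle}) on
$[t_j^-,t_{j+1}^-]$, and using (b) and (c), we find for $j<k$
\[
|\omega_j-\varphi_j-\omega_{j+1}|\leq C''\theta|\omega_{j+1}|+\theta^2 .
\]
Since $\varphi_{j+1}=-\varphi_j$, the numbers $y_j=\omega_j-\varphi_j/2$
satisfy
\[
|y_j-y_{j+1}|\leq C''\theta(|y_{j+1}|+\theta).
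\]
Only $O(1/\theta)$ indices $j\leq k$ have $t_j^-\geq t_*$, so
$|\omega_j|\leq C''\theta$ for all of them. By (\ref{angle}), the same bound
holds for the angle from $b_j$ to $b$ on all of $[t_{j-1}^-,t_j^-]$. Now (c),
(\ref{det}) and (\ref{rot}) give
\begin{equation}\label{past}
g>0,\quad|\sigma_{12}|\leq3\delta m,\quad
|E|+|S|+|H-\beta m|\leq C''\theta m\quad\hbox{on }[t_*,t_k].
\end{equation}
Summing the integrals in (c), and using (d) and Lemma \ref{release}, we also
get
\begin{equation}\label{intD}
\int_{t_*}^T\cD\,dt\leq C''.
\end{equation}

\emph{Step 3. Tuning the layer.} For $|y|\leq\delta m(t_*)$, consider the layer
starting at time $t_*$ with
\[
\sigma_{12}'=y,\qquad H'=H,\qquad\det\sigma'=\det\sigma,\qquad g'>0 .
\]
By (\ref{frame}) and (\ref{intD}) it exists up to time $T$, with
$m_k/C''\leq H'\leq C''m_k$. By (\ref{det}) and (\ref{detsmall}),
$\det\sigma'\leq Cm_k$.

Follow this layer as long as $t\leq t_{k+1}$ and $|\sigma_{12}'|\leq\delta m$.
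By (\ref{det}) and continuity, $g'>0$ and $|g'/H'-1|\leq C''\theta$. The same
bound holds for $g/H$ on $[t_*,t_k]$. We have
\begin{equation}\label{logH}
\frac d{dt}\log H'=2aE\,\frac{g'}{H'}+O(\kappa).
\end{equation}
On $[t_*,t_k^-]$ we compare this with the same equation for $H$, using
(\ref{intD}). After $t_k^-$ we use (\ref{BV}). This gives
$|H'-\beta m|\leq C''\theta m$. Using (\ref{det}) once more, we get
\begin{equation}\label{held}
g'/H'=1+O(\theta),\qquad \tfrac12\beta m\leq g'-\kappa\leq2\beta m .
\end{equation}

Recall that $|S|\leq C''\theta m$, which is much smaller than $\delta m$, and
that $\dot m=\frac{10}9m^{19/10}$. So the last equation in (\ref{frame}) shows
that $\sigma'_{12}$ crosses the curves $\pm\delta m$ transversally and
outwards. Let $U_\pm$ be the set of $y$ for which the first contact is with
$\pm\delta m$ and occurs strictly before $t_{k+1}$. These two sets are
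disjoint, relatively open, and contain $\pm\delta m(t_*)$ respectively. Each of
them therefore has a relative boundary point, which belongs to neither. For
such a point the first contact occurs exactly at $t_{k+1}$, with the
corresponding sign. So we can choose $y$ such that
\begin{equation}\label{tuned}
|\sigma_{12}'|\leq\delta m\ \hbox{ on }[t_*,t_{k+1}],\qquad
\sigma_{12}'(t_{k+1})=-(-1)^{k+1}\delta m(t_{k+1}).
\end{equation}

\emph{Step 4. The layer is small in the past.} Let $n=|H'-H|+|g'-g|$. At time
$t_*$ we have $n\leq C\delta|s_{12}|$, by (\ref{det}). Note that
$d'\sigma_{12}'-d\sigma_{12}=s_{12}(d-\sigma_{12}')$, and that
$|d|\leq4\delta m$ on $[t_*,t_k]$. On this interval (\ref{frame}),
(\ref{s12}), (\ref{past}) and (\ref{held}) give
\[
\dot n\leq C\delta m(n+|s_{12}|),\qquad
\frac d{dt}|s_{12}|\geq\frac\beta2m|s_{12}|-4\delta mn .
\]
So the inequality $n\leq|s_{12}|$ persists, and $|s_{12}|$ grows at least at
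the rate $\beta m/4$. Since $|s_{12}(t_k)|\leq4\delta m_k$, we obtain
\begin{equation}\label{decay}
|s(t)|\leq m_k\exp\Big(-\frac\beta4\int_t^{t_k}m\,dt'\Big),\qquad
t_*\leq t\leq t_k .
\end{equation}

On $[0,t_*]$ we have $|\sigma|+\cD\leq Cm$. So any solution of
(\ref{layerODE}) satisfies $\big|\frac d{dt}|s|\big|\leq C_3m|s|$ there, as
long as $|s|\leq1$, where $C_3$ depends only on $a$. Fix $B=2+16C_3/\beta$.
Then
\[
2C_3\int_0^{t_*}m\,dt\leq\frac\beta8\int_{t_*}^{t_k}m\,dt,\qquad
\int_{t_*}^{t_k}m\,dt\geq c\theta m_k^{1/10}.
\]
Continue the layer backwards to $t=0$, and let $s_0$ be its value there. Then
solve forwards from $\eta s_0$. With (\ref{decay}), this gives the first bound
in (\ref{profile}). All these layers are positive definite, so the second
bound follows from (\ref{logH}) and (\ref{intD}).

In particular $|s(t,1)|\leq m_k\exp(-cm_k^{1/20})$ on $[0,t_k^-]$. This proves
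(b) for the layer.

\emph{Step 5. The gain.} By (c), (d), (\ref{rot}) and Step 4,
$H'(t_k^-)=\beta m_k(1+O(\theta\delta))$. By (\ref{ES}) and Lemma
\ref{release},
\[
\int_{t_k^-}^{t_{k+1}}E\,dt=\frac{\pi\theta}q+O(\theta\delta).
\]
Define $m_{k+1}=H'(t_{k+1})/\beta$. From (\ref{BV}), (\ref{logH}) and
(\ref{held}) we get
\begin{equation}\label{gain}
m_{k+1}=m_k\big(1+c_0\theta+O(\theta\delta)\big),
\end{equation}
and also $|H'-\beta m|\leq C\theta m$ on $[t_k^-,t_{k+1}]$.

Define $S_{k+1}=\sigma_{12}(T)$. By Lemma \ref{release}, at time $T$ the
numbers $\hat\sigma_{11}$ and $\hat\sigma_{22}-\frac\beta\alpha m_k$ are at
most $C'\theta^2m_k$ in size. So (\ref{rot}) gives
\[
S_{k+1}=S_k+\frac\beta\alpha\varphi_km_k+O(\theta^2m_k).
\]
Hence $S_k+\frac\beta{2\alpha}\varphi_km_k$ changes by $O(\theta^2m_k)$ when
$k$ is replaced by $k+1$. The bound $C_1\theta m_k$ increases by at least
$\frac12C_1c_0\theta^2m_k$. So (a) holds if $C_1$ is large.

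\emph{Step 6. Conditions {\rm(c)} and {\rm(d)}.} The pointwise bounds in (c)
are now known, with a constant $C'$. For the integral, put
$z=\sigma_{12}'-S^\flat$. On $[t_k^-,t_{k+1}]$ we have
\[
d'=-z+O(m_k^{4/5}),\qquad\dot z=(g'-\kappa)z-\dot S^\flat+O(m_k^{9/5}).
\]
We integrate backwards from $t_{k+1}$ and use (\ref{held}) and (\ref{BV}):
\[
\int_{t_k^-}^{t_{k+1}^-}|z|\,dt\leq C\exp(-cm_k^{1/20})
+\frac C{m_k}\int_{t_k^-}^T|\dot S^\flat|\,dt+Cm_k^{-1/10}\leq C'\theta .
\]
With the bound on $\int|E|$ in (\ref{BV}), this proves (c) if $C_2$ is large in
terms of $C_1$.

On $[t_k^+,T]$, condition (e) for $\cH_k$ gives $|E|+|d|\leq Cm_k^{2/3}$ and
$\int\cD\,dt\leq Cm_k^{-7/30}$. By (\ref{frame}), both $\sigma_{12}$ and $H'$
vary by $O(m_k^{23/30})$ there. Since $23/30<4/5$, condition (d) follows from
this and (\ref{tuned}).

\emph{Step 7. The residual strain is hardly amplified.} We may now apply Lemma
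\ref{release} to the layer as well. Let $t'=\frac12(t_{k+1}+t_{k+1}^+)$. On
$[t',T]$,
\[
|g'+\beta m_{k+1}|+|g+\beta m_k|\leq C'\theta^2m_k .
\]
Regard (\ref{s12}) as a linear equation and split $s_{12}=f_1+f_2$, where
$f_1$ solves the homogeneous equation and $f_2(t')=0$. Then $|f_1|\leq1$ on
$[t_{k+1}^+,T]$. Let $f_0$ solve
\[
\dot f_0=-\beta m_{k+1}f_0+\beta(m_{k+1}-m_k)d,\qquad f_0(t')=0 .
\]
Duhamel's formula and Young's inequality give, with norms on $[t',T]$,
\[
\|f_2\|_{L^\infty}\leq Cm_k^{1/2}\|d\|_{L^2},\qquad
\|f_2-f_0\|_{L^2}\leq C'\theta^2\|d\|_{L^2}.
\]
Extend $d$ by zero outside $[t',T]$. The map $d\mapsto d-f_0$ is the Fourier
multiplier
\[
\frac{i\omega+\beta m_k}{i\omega+\beta m_{k+1}},
\]
which has modulus at most one. Since $E'=E$ and $d'=d-s_{12}$, we conclude that
on $[t_{k+1}^+,T]$
\[
\|\cD'\|_{L^2}\leq(1+C'\theta^2)m_k^{1/10}+1,\qquad
\|\cD'\|_{L^\infty}\leq m_k^{2/3}+Cm_k^{3/5}.
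\]
In view of (\ref{gain}), this proves (e).

Each inequality in $(\mathrm P_{k+1})$ has been obtained with enough room to
absorb an error $C\exp(-m_k^{1/10})$. This completes the proof for $k\geq1$.

For $k=0$, take $b_1=(1,0)$, $t_*=0$ and $S_1=0$. Then $E=d=S=0$, so Steps 1, 2
and 5 are not needed, and (a) holds by the choice of $m_1$. By (\ref{frame}),
$H'=\beta m_1+O(m_1^{1/2})$ on $[0,T]$. Step 3 is unchanged, and Step 4 applies
on $[0,t_1]$. Step 6 applies with $S^\flat=0$, and Step 7 with $f_2=0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
Choose smooth even functions $\Phi$ and $f$, supported in the unit disc, such
that $\Phi=x_1^2/2$ and $f=0$ near the origin, and $\nabla^2\Phi+fI\geq0$
everywhere. The divergence of $\nabla^2\Phi+fI$ is a gradient. Hence
\[
v^{(0)}=0,\qquad\sigma^{(0)}=I+m_1e^{-\kappa t}(\nabla^2\Phi+fI)
\]
is a smooth symmetric solution of (\ref{sys}), and its history is $\cH_0$. For
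a large constant $K$, depending only on $a$ and $\theta$, put
\[
M_k=K\min(m,m_k),\qquad\Lambda_k=11Km_k^{1/10},\qquad
\ell_0=1,\qquad\ell_{k+1}=e^{-3C_\sharp\Lambda_k}\ell_k .
\]
Since $\int_0^T\min(m,m_k)\,dt\leq10m_k^{1/10}$, the pair $(M_k,\Lambda_k)$
satisfies (\ref{Lambda}).

Suppose that we have solutions $(v^{(j)},\sigma^{(j)})$, $j\leq k$, whose
histories satisfy $(\mathrm P_1),\dots,(\mathrm P_k)$. We take the layer given
by Lemma \ref{step} and insert it by Lemma \ref{insert}, with parameters
$(M_k,\Lambda_k,\ell_k)$. The history of the new solution
$(v^{(k+1)},\sigma^{(k+1)})$ then satisfies $(\mathrm P_{k+1})$.

Let us check the hypotheses of Lemma \ref{insert}. By (ii),
$\|v^{(k)}\|_\infty\leq\sum_je^{-\Lambda_j}\leq1/2$. By (ii) and
(\ref{profile}), the insertion into $(v^{(j)},\sigma^{(j)})$ increases
$\|\nabla v\|_\infty+\|\sigma\|_\infty$ by at most $C''m_j$ at times when
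$m(t)\geq cm_j$. At the other times the increase is at most
$3\exp(-c\theta m_j^{1/10})$. The $m_j$ grow geometrically. So, if $K$ is a
large multiple of $C''/\theta$,
\begin{equation}\label{uniform}
\|\nabla v^{(k)}(t)\|_\infty+\|\sigma^{(k)}(t)\|_\infty\leq M_k(t)\leq Km(t).
\end{equation}
Likewise $|s(t,\eta)|\leq M_k(t)$. By (iii), the initial data have norm at most
$Cm_0+C\sum_{j\leq k}\ell_j^{-r}\leq e^{\Lambda_k}\ell_k^{-r}$ in
$C^{1+r}\times C^r$, for $r=\frac12,\frac32$. So the construction continues for
all $k$.

Summing a geometric series, we find $\log(1/\ell_{k+1})\leq K'm_k^{1/10}$,
where $K'$ depends only on $a$ and $\theta$. By (iii) and (\ref{profile}), two
consecutive initial data differ in $C^{1+r}\times C^r$ by at most
\[
C\exp\big(-(c\theta-rK')m_k^{1/10}\big).
\]
Fix $r\in(0,1)$ with $rK'<c\theta$, and let $\gamma=r/2$. Then the initial data
converge in $C^{1+r}\times C^r$. By (iii), the limit is smooth away from the
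origin, equals $(0,I)$ outside the unit disc, and has $\sigma(0)\geq\frac12I$.

Let $T'<T$. By (\ref{uniform}) and Lemma \ref{tame}, the solutions are bounded
in $L^\infty(0,T';C^{1+r}\times C^r)$. The $L^2$ energy estimate and
(\ref{uniform}) bound $(v^{(k)},\sigma^{(k)}-I)$ in $L^\infty(0,T';L^2)$. The
equations give equicontinuity in time with values in $L^\infty$, and hence, by
interpolation, in $C^{1+\gamma}\times C^\gamma$. So a subsequence of
$(v^{(k)},\nabla v^{(k)},\sigma^{(k)})$ converges locally uniformly on
$[0,T)\times\R^2$. The limit $(v,\sigma)$ solves (\ref{sys}) and lies in the
class stated in the theorem.

We have $\|v\|_\infty\leq1/2$. The free energies (\ref{free}) of the initial
data are bounded, so $v$ is bounded in $L^2$ on $[0,T)$. The upper bound in
(\ref{rate}) is (\ref{uniform}). Finally $t_j^-\to T$, so every $t<T$ lies in
some interval $[t_{j-1}^-,t_j^-]$. There (c) gives
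$\sigma_{11}\geq H/(2\beta)\geq m/3$ for $\cH_j$. By (b), we deduce that
$|\sigma^{(k)}(t,0)-I|\geq m(t)/4$ for all $k\geq j$. This is the lower bound
in (\ref{rate}).
{\hfill$\square$\medskip}

\begin{rem}\label{endpoints}
The proof uses both restrictions on $a$. The gain
$c_0=2\pi a/\sqrt{1-a^2}$ in (\ref{gain}) vanishes at $a=0$. At $a=1$ we have
$\beta=0$, so $g<0$ for every positive $\sigma$, and no layer is unstable.
The estimates of Section \ref{S2} hold for these values too, but a singularity
there would need a different mechanism.
\end{rem}

\section*{Appendix}

It remains to prove Lemmas \ref{thin} and \ref{release}.

\medskip
\noindent\textbf{Proof of Lemma \ref{thin}.}
By scaling we take $L=1$. We use the coordinates $x_1=x\cdot\bt$ and
$x_2=x\cdot\bn$. Write
\[
s(x)=\int e^{i\xi\cdot x}\,\widehat\Sigma(k)\,dk,\qquad
\xi=F^{-\top}(k_1b+h^{-1}k_2b^\perp).
\]
Since $F^{-\top}b^\perp=(Fb)^\perp$ is parallel to $\bn$, the component $\xi_1$
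does not depend on $k_2$. We have
\[
|\xi_1|\lesssim|k_1|,\qquad|k_1|+|k_2|/h\lesssim|\xi|\lesssim|k|/h,\qquad
|\widehat\Sigma|+|\nabla\widehat\Sigma|\lesssim(1+|k|)^{-10},
\]
and
\[
u(x)=\int e^{i\xi\cdot x}\,i\xi^\perp\,
\frac{\xi^\perp\cdot\widehat\Sigma\xi}{|\xi|^4}\,dk .
\]
This gives the bounds on $\nabla^{1+j}u$ in (\ref{thin2}), and also
\[
\|u\|_\infty\lesssim\int\frac{h|\widehat\Sigma|}{h|k_1|+|k_2|}\,dk
\lesssim h\log(1/h).
\]
The decay of $u$ follows from the homogeneity of $\mathcal K$.

The multiplier that gives $\nabla u$ is smooth, even and homogeneous of degree
zero. At $\xi=\pm\bn$ it sends $s$ to $-s_{12}\,\bt\otimes\bn$. So the
multiplier that gives $\cE$ is bounded by $C|\xi_1|/|\xi|$. Therefore
\begin{align*}
\|\cE\|_\infty&\lesssim\int\frac{h|k_1||\widehat\Sigma|}{h|k_1|+|k_2|}\,dk
\lesssim h\log(1/h),\\
\|\cE\|_2^2&\lesssim h\int\frac{h^2k_1^2|\widehat\Sigma|^2}{(h|k_1|+|k_2|)^2}\,dk
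\lesssim h^2 .
\end{align*}
Interpolation gives the bound on $\|\cE\|_4$.

Finally, $|\partial_1s|\lesssim1$ and $|\partial_2s|\lesssim h^{-1}$. To bound
$u\cdot\nabla s$ it is thus enough to show that $|u_2|\lesssim h^2\log(1/h)$ on
the support of $s$. On that set $|x_2|\lesssim h$, and
$\partial_2u_2=\cE_{22}$. So we need only consider the line $x_2=0$. For a
constant symmetric matrix $Q$ and $\xi_1\neq0$,
\[
\int_\R\frac{\xi^\perp\cdot Q\xi}{|\xi|^4}\,d\xi_2
=\int_\R\frac{\xi_1\xi_2(Q_{22}-Q_{11})+(\xi_1^2-\xi_2^2)Q_{12}}{|\xi|^4}\,d\xi_2=0 .
\]
In the formula for $u_2(x_1,0)$ we may therefore replace $\widehat\Sigma(k)$ by
$\widehat\Sigma(k)-\widehat\Sigma(k_1,0)$. This yields
\[
|u_2(x_1,0)|\lesssim\int\frac{h^2|k_1|}{(h|k_1|+|k_2|)^2}\,
\frac{\min(|k_2|,1)}{(1+|k_1|)^{10}}\,dk\lesssim h^2\log(1/h),
\]
as required.
{\hfill$\square$\medskip}

\noindent\textbf{Proof of Lemma \ref{release}.}
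On $[t_k^-,T]$ write $g=\rho\cos\psi$ and $q\sigma_{12}=\rho\sin\psi$. By (d)
and (\ref{det}), $\rho=\beta m_k+O(m_k^{4/5})$. Equations (\ref{frame}) give
\[
\rho^2\dot\psi=-q\rho^2d-q\sigma_{12}(2aEH-a\kappa).
\]
Since $d=S-\sigma_{12}$, we obtain
\begin{equation*}
\dot\psi=-qd+O(m_k^{4/5})=\beta m_k(\sin\psi-\sin\psi_-)+O(m_k^{4/5}),
\end{equation*}
where $\psi_-=\arcsin(qS_k/(\beta m_k))$. By (a), $|\psi_-|\leq C'\theta$.

The field $\sin\psi-\sin\psi_-$ has the repelling zero $\psi_-$ and the
attracting zero $\psi_+=-(-1)^k\pi-\psi_-$. By (d), and since $g(t_k)>0$, the
value $\psi(t_k)$ lies between them, at a distance comparable to $\delta$ from
$\psi_-$. We compare with the autonomous equation, forwards and backwards from
$t_k$. This shows that $\psi$ stays within $O(m_k^{-1/5})$ of the interval with
endpoints $\psi_\pm$. It also shows that
\[
\psi(t)=\psi_\pm+O(m_k^{-1/5})\qquad\hbox{when }
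\pm(t-t_k)\geq Cm_k^{-1}\log m_k .
\]
These two ranges of times contain $[\frac12(t_k+t_k^+),T]$ and $t_k^-$,
respectively.

The stated values of $\sigma_{12}$ and $g$ follow at once. Since
$T-t_k^-\leq Cm_k^{-9/10}$, for $t\geq\frac12(t_k+t_k^+)$ we also have
\[
q\int_{t_k^-}^td\,dt'=\psi_--\psi_++O(m_k^{-1/10})=(-1)^k\pi+O(\delta).
\]
Finally, $(-1)^kd\geq-Cm_k^{4/5}$ on $[t_k^-,T]$. So the integral of $|d|$ is
bounded as well.
{\hfill$\square$\medskip}

\end{document}
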